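# Sen weights and a $q$-expansion principle for overconvergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the depleted overconvergent Hilbert cusp forms of a given weight form the continuous dual of the ring of analytic functions on a rigid space of Galois representations. This space is cut out of the generic fibre of the big Hecke algebra by prescribing the determinant on inertia at $p$ and the Sen polynomials. In particular, a pro-modular Galois representation comes from an overconvergent eigenform if and only if it has the expected Sen weights. This proves Gouvêa's conjecture and its converse for every totally real field and every prime, with no local or residual hypothesis. The main tool is a Schwarz lemma for classical points.

## 1. Introduction

### 1.1. Overconvergent eigenforms of infinite slope

Let $p$ be a prime and let $F$ be a totally real field of degree $d\geq 1$, in which $p$ may ramify. Let $L$ be a finite extension of $\mathbb Q_p$ splitting $F$, with integers $\mathcal O$, uniformiser $\varpi$ and residue field $\mathbb F$. We enlarge $L$ when convenient. Put $\Sigma=\operatorname{Hom}(F,L)$ and $\mathcal O_p=\mathcal O_F\otimes\mathbb Z_p$.

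Fix $N\geq1$ prime to $p$. Let $\mathbb T$ be the big Hecke algebra of cusp forms for $\mathrm{GL}_2/F$ of tame level $N$, generated by the operators away from $Np$. Let $\mathfrak m$ be its Jacobson radical and $\mathcal Z$ its rigid generic fibre. A point $x\in\mathcal Z$ is the eigensystem of a $p$-adic cusp form, and has a semisimple Galois representation $\rho_x$.

The space $\mathcal Z$ has dimension $2d+1$, whereas the eigenvariety has dimension $d+1$. Thus finite slope forms account for few of the $\rho_x$. Our first goal is to decide which $\rho_x$ are overconvergent when infinite slope is allowed.

A *weight* is a pair $(\kappa,\nu)$ of continuous characters $\mathcal O_p^\times\to L^\times$ such that $\kappa\nu^{-2}$ factors through the norm. Near $1$ we write
$$\kappa(t)=t^k:=\prod_\sigma\sigma(t)^{k_\sigma},\qquad \nu(t)=t^{-a},\qquad k,a\in L^\Sigma .$$
For $F=\mathbb Q$ the usual weights are those with $\nu=1$. The central Hecke operators give a character $\eta\colon\mathcal O_p^\times\to\mathbb T^\times$, and an eigenform of weight $(\kappa,\nu)$ always satisfies $\eta_x=\kappa\nu^{-2}$.

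**Theorem 1.1.** *Let $x\in\mathcal Z(L)$ and let $(\kappa,\nu)$ be a weight with $\eta_x=\kappa\nu^{-2}$. The following are equivalent.*

1. *$\rho_x$ is attached to an overconvergent cuspidal eigenform of weight $(\kappa,\nu)$.*
2. *There is such an eigenform of tame level $N^3$ that is killed by $U_v$ for all $v\mid Np$.*
3. *For each $\sigma\in\Sigma$, the $\sigma$-Sen weights of $\rho_x$ are $a_\sigma$ and $a_\sigma+k_\sigma-1$.*

*In particular, every point of $\mathcal Z$ comes from an overconvergent eigenform of some weight.*

**Remark 1.2.** For $F=\mathbb Q$, Gouvêa conjectured (1)⇒(3) and suggested the converse [Go, Conj. 4]. The conjecture was proved by Howe [Ho1] and Pan [Pa1, Pa2]. Pan also proved the converse for $F=\mathbb Q$ when $\rho_x|_{G_{\mathbb Q_p}}$ is irreducible [Pa1, Thm. 6.4.11]; see the survey [Pa3, §3.1]. His proof uses Colmez's Kirillov model in the $p$-adic local Langlands correspondence for $\mathrm{GL}_2(\mathbb Q_p)$. Ours uses neither this correspondence nor completed cohomology.

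Theorem 1.1 is the infinite slope counterpart of Kisin's conjectural description of finite slope forms [Ki]. It can be combined with any pro-modularity theorem, such as [Em, Thm. 1.2.3] or [OA1].

### 1.2. A $q$-expansion principle for overconvergence

Overconvergent forms are equivariant functions on the infinite level spaces $\mathcal X_{\Gamma(p^\infty)}(\epsilon)_a$ for $\epsilon>0$ [BHW]. For modular curves, Heuer [He] showed that $q$-expansions detect whether a function on such a space vanishes, descends to finite level or extends over the cusps. We address the question of which $q$-expansions extend from $\epsilon=0$ to some $\epsilon>0$.

Let $\mathfrak a$ run through representatives of the narrow class group that are prime to $Np$, including $\mathcal O_F$. A $p$-adic cusp form $f$ has $q$-expansions $f_{\mathfrak a}=\sum c_{\mathfrak a}(\xi,f)q^\xi$, indexed by totally positive $\xi\in\mathfrak a^{-1}$. We call $f$ *depleted* if $U_vf=0$ for all $v\mid Np$.

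Suppose that $f$ is depleted of weight $(\kappa,\nu)$ and that the Hecke operators act on it through $\mathbb T$. Put $\mu_f(T)=c_{\mathcal O_F}(1,Tf)$. Then
$$f_{\mathfrak a}=\sum_{(\xi\mathfrak a,Np)=1}\nu(\xi)\,\mu_f(T_{\xi\mathfrak a})\,q^\xi .\tag{1.1}$$

Let $S^\dagger_{\kappa,\nu}$ be the space of such $f$ that are overconvergent of tame level $N^3$. It contains all depleted overconvergent cusp forms of level $N$ and weight $(\kappa,\nu)$. For $F=\mathbb Q$ and $N=1$ it is the kernel of $U_p$ on overconvergent cusp forms.

Let $P_\sigma\in\mathcal O(\mathcal Z)[z]$ be the $\sigma$-Sen polynomial. Define a closed analytic subspace, not necessarily reduced, by
$$\mathcal Z_{\kappa,\nu}=\{\eta=\kappa\nu^{-2},\ P_\sigma(a_\sigma)=0\text{ for all }\sigma\}\subseteq\mathcal Z .$$
A *distribution* on a closed subspace of $\mathcal Z$ is a continuous linear form on its Fréchet algebra of functions. It is determined by its values on $\mathbb T$.

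**Theorem 1.3** ($q$-expansion principle for overconvergence). *The map $f\mapsto\mu_f$ is a Hecke-equivariant topological isomorphism*
$$S^\dagger_{\kappa,\nu}\xrightarrow{\ \sim\ }\mathcal O(\mathcal Z_{\kappa,\nu})'.$$
*Thus a depleted $p$-adic cusp form $f$ of level $N$ and weight $(\kappa,\nu)$ is overconvergent if and only if both of the following hold.*

1. *There are $C>0$ and $\tau<1$ with $|\mu_f(T)|\le C\tau^j$ for all $j$ and all $T\in\mathfrak m^j$.*
2. *The resulting distribution on $\mathcal Z$ is killed by every $P_\sigma(a_\sigma)$.*

*Moreover, generalised eigenforms span a dense subspace of $S^\dagger_{\kappa,\nu}$.*

Depletion at $p$ cannot simply be dropped. For $F=\mathbb Q$, an eigenform $f\in S^\dagger_{\kappa,1}$ gives $p$-adic forms $\sum_j\alpha^jf(q^{p^j})$, $0<|\alpha|<1$, with the same eigenvalues away from $p$. By [Ki], these can only overconverge if the Galois representation has a crystalline period.

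### 1.3. A Schwarz lemma for classical points

Let $\mathcal W_m$ be the set of $(k,a)\in\mathbb Z_{\ge2}^\Sigma\times\mathbb Z_{\geq0}^\Sigma$ for which $w=k_\sigma+2a_\sigma$ is independent of $\sigma$ and at most $m$. Let $\mathcal Z_m\subset\mathcal Z(\overline L)$ be the set of classical points of level $N$ with weight in $\mathcal W_m$. We exhaust $\mathcal Z$ by affinoids $\operatorname{Sp}A_r$, $r<1$, with Banach norms $\|\cdot\|_r$.

**Theorem 1.4.** *For every $r<1$ there are $r'\in(r,1)$, $C>0$ and $\tau<1$ such that all $\mathcal Z_m$ lie in $\operatorname{Sp}A_{r'}$, and every $T\in A_{r'}$ vanishing on $\mathcal Z_m$ satisfies*
$$\|T\|_r\le C\tau^m\|T\|_{r'} .$$

We prove this in §4, by combining a count of classical points with a bound obtained from supersingular discs in §3. Dually, every distribution on $\mathcal Z$ is approximated at a geometric rate by combinations of classical points. In §5 we turn these approximations into a series of nearly holomorphic forms that converges beyond the ordinary locus. The Sen condition says that its sum is holomorphic.

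The overall argument is modelled on the Bernstein–Walsh theorem and Siciak's theorem on separately analytic functions in complex analysis.

## 2. Hilbert modular forms and the big Hecke algebra

The constants $C,c>0$ and $\tau<1$ may change from line to line, but never depend on $m$ or $j$. We write $|\cdot|_W$ for the supremum norm on $W$. Neighbourhoods and compactness refer to Berkovich spaces.

### 2.1. Recollections on Hilbert modular forms

An *algebraic weight* is a pair $\lambda=(k,a)\in\mathbb Z^\Sigma\times\mathbb Z^\Sigma$ with $w=k_\sigma+2a_\sigma$ independent of $\sigma$. It is *regular* if all $k_\sigma\ge2$. Let $\mathbf M$ be the quotient of $(\operatorname{Res}_{F/\mathbb Q}\mathbb G_m)^2_L$ whose characters are the algebraic weights.

Fix a sufficiently divisible multiple $N'$ of $N^3$, prime to $p$. Let $X/L$ be the Hilbert modular variety for $\mathrm{GL}_2/F$ of level $K_1(N')$. The automorphic line bundles define an $\mathbf M$-torsor $\mathcal T\to X$. A point of $\mathcal T$ is represented by an abelian variety $A$ with real multiplication and level structure, together with generators $\omega$ of $\omega_A$ and $\iota$ of $\wedge_F^2H^1_{\mathrm{dR}}(A)$. A form of weight $\lambda$ is a function on $\mathcal T$ with
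$$f(t\omega,u\iota)=t^{-k}u^{-a}f(\omega,\iota).$$

The Pappas–Rapoport model gives a smooth $\mathcal O$-model of $\mathcal T$, on which the Hecke correspondences at $v\nmid N'p$ are finite étale [RX, Di]. The operators $T_v$ and $S_v$ are $\mathrm N(v)^{-1}$ and $\mathrm N(v)^{-2}$ times the respective correspondences.

An eigenform of regular weight $\lambda$ has a Galois representation with Frobenius polynomials $z^2-T_vz+\mathrm N(v)S_v$. We normalise Sen weights so that its $\sigma$-weights are $a_\sigma$ and $a_\sigma+k_\sigma-1$. It satisfies local-global compatibility at all finite places (see [Sk]).

Let $S_\lambda(N)$ denote the cusp forms of level $K_1(N)$. For an eigensystem $x$ in $S_\lambda(N)$, let $g_x$ be the depleted eigenform with coefficients $\xi^{-a}T_{\xi\mathfrak a}(x)$ for $\xi\mathfrak a$ prime to $Np$. It is classical of level $K_1(N^3)\cap K_0(p^2)$.

### 2.2. The analytic setup

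As in [He], $\mathcal X$ denotes the analytification of $X$, $\mathcal X_{\mathrm{gd}}$ the good reduction locus and $\mathcal X^*$ the minimal compactification. We append $(\epsilon)$ for the locus $|\mathrm{Ha}|\ge|p|^\epsilon$.

Let $\mathcal I\subset\mathcal T(\mathbb C_p)$ be the image of the Igusa tower. At its points, $A$ has good ordinary reduction, $\omega$ comes from a trivialisation of the formal group, and $\iota$ is $u\in\mathcal O_p^\times$ times the class of a prime-to-$p$ polarisation. The image $\mathbf M_\infty$ of $(\mathcal O_p^\times)^2$ in $\mathbf M$ acts on $\mathcal I$.

Katz's $p$-adic cusp forms make up a Banach space of functions on $\mathcal I$. They have a $q$-expansion for each pair $(\mathfrak a,u)$, and $|f|_{\mathcal I}$ is the supremum of the absolute values of the coefficients [Ka, §1.9]. A form has weight $(\kappa,\nu)$ if it transforms under $\mathbf M_\infty$ by $\kappa(t)^{-1}\nu(u)$. In that case one only needs $u=1$.

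We use the overconvergent forms of Andreatta–Iovita–Pilloni [AIP1, AIP2], which agree with the perfectoid ones by [BHW]. Their construction gives numbers $\epsilon_n\to0$, affinoid open subgroups $\mathbf M_n$ shrinking to $\mathbf M_\infty$, and decreasing open subspaces $\mathcal F_n\subset\mathcal T^{\mathrm{an}}$. Each $\mathcal F_n$ is a Hecke-stable $\mathbf M_n$-torsor over $\mathcal X(\epsilon_n)$ containing $\mathcal I$.

For large $n$, the functions on $\mathcal F_n$ that are homogeneous of weight $(\kappa,\nu)$ form a line bundle, which extends to the toroidal boundary. An overconvergent cusp form is a section of this bundle, for some $n$, that vanishes on the boundary.

We write $\mathcal F_n^{\mathrm{ord}}$ for the part of $\mathcal F_n$ over $\mathcal X_{\mathrm{gd}}(0)$. We always take $n$ so large that the canonical subgroup of level $p^2$ exists. Forms of level $K_0(p^2)$, such as $g_x$, then define functions on $\mathcal F_n$.

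Let $\mathcal P\to\mathcal T$ be the bundle of $F$-linear splittings of the Hodge filtration. It is a torsor over $X$ under $\mathbf P=\mathbf M\ltimes\mathbb G_a^\Sigma$. The unit root splitting lifts $\mathcal I$ to $\mathcal P$.

The Gauss–Manin connection gives commuting, Hecke-equivariant vector fields $\theta_\sigma$ on $\mathcal P$. The field $\theta_\sigma$ raises $k_\sigma$ by $2$ and lowers $a_\sigma$ by $1$. On $\mathcal I$ it preserves $p$-adic cusp forms and multiplies the coefficient of $q^\xi$ by $\sigma(u\xi)$ [Ka, §2.6]. For suitable root vectors $\delta_\sigma\in\operatorname{Lie}\mathbf P$, every holomorphic $g$ of weight $(k,a)$ satisfies the usual $\mathfrak{sl}_2$-identity
$$\delta_\sigma\theta^\beta g=\beta_\sigma(\beta_\sigma+k_\sigma-1)\,\theta^{\beta-1_\sigma}g,\qquad\beta\in\mathbb Z_{\ge0}^\Sigma,\tag{2.1}$$
where $1_\sigma$ is the $\sigma$-th basis vector.

### 2.3. The generic fibre of the Hecke algebra

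Let $\mathcal H=\mathcal O[T_v,S_v:v\nmid Np]$, and let $\mathbb T_\lambda$ be its image in $\operatorname{End}S_\lambda(N)$. By definition, $\mathbb T$ is the closure of the image of $\mathcal H$ in $\prod_{\lambda\text{ regular}}\mathbb T_\lambda$. It is reduced, $\mathcal O$-flat, Noetherian, semilocal and complete, and it carries a two-dimensional pseudorepresentation.

We write $\mathcal H',\mathbb T',\mathfrak m',\mathcal Z'$ for these objects at level $N'$. By Chebotarev's theorem, $\mathbb T'\to\mathbb T$ is surjective.

Let $\beta\equiv1\bmod N'$ be totally positive and prime to $p$. Then $\mathrm N(\beta)^2S_{(\beta)}$ acts on $\mathcal T$ as $(\beta^{-1},\beta^{-2})\in\mathbf M_\infty$, hence on weight $(\kappa,\nu)$ by $\kappa\nu^{-2}(\beta)$. These operators extend by continuity to the character $\eta$, whose value on $\mathbb T_\lambda$ is $\mathrm N(t)^w$.

Choose a finite map $\Lambda=\mathcal O[[t_1,\dots,t_e]]\to\mathbb T$ and module generators $b_1,\dots,b_l$. For $r<1$ in $p^{\mathbb Q}$, let $\Lambda_r$ be the Tate algebra of radius $r$, with Gauss norm $|\cdot|_r$. Put $A_r=\mathbb T\otimes_\Lambda\Lambda_r$, with the norm
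$$\|T\|_r=\min\Big\{\max_i|h_i|_r: T=\sum h_ib_i\Big\}.$$
Then $\mathcal O(\mathcal Z)=\varprojlim A_r$, and Theorem 1.4 does not depend on these choices. Elements of $\mathfrak m^j$ have $\|T\|_r\le C\tau^j$. Conversely, an $\mathcal O$-linear map from $\mathbb T$ to a Banach space that is bounded by $C\tau^j$ on $\mathfrak m^j$ extends to $A_r$ for $r\geq\tau$, with norm at most $C$.

The Sen polynomials of the $\rho_x$ are the specialisations of monic quadratic polynomials $P_\sigma\in\mathcal O(\mathcal Z)[z]$. This is a case of [PQ, Prop. 1.1]. It also follows from Sen theory for families of representations [BC], as follows.

By oddness, the pseudorepresentation over $A_r$ comes from a generalised matrix algebra whose off-diagonal entries are fractional ideals $I,J$. This gives a representation over an affinoid completion of the graded ring $A_r[Iy,Jy^{-1}]$. Rescaling $y$ by a unit conjugates the representation. Hence its Sen polynomial has coefficients in the degree zero part $A_r$.

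We let $\mathbf w\in\mathcal O(\mathcal Z)$ be $1$ plus the sum of the roots of $P_\sigma$. Comparing with the determinant gives $\eta(t)=\mathrm N(t)^{\mathbf w}$ for $t$ near $1$, locally on $\mathcal Z$.

### 2.4. Izumi's theorem and Bernstein inequalities

**Theorem 2.1** (Izumi–Rees; [Re], [HS]). *Let $(R,\mathfrak n)$ be an excellent local domain whose completion is a domain. Let $v$ be a divisorial valuation centred at $\mathfrak n$, that is, a discrete valuation whose residue field has transcendence degree $\dim R-1$ over $R/\mathfrak n$. Then there is $C$ such that, for $g\in R$, the inequality $v(g)\ge Cj$ implies $g\in\mathfrak n^j$.*

Let $Y/L$ be a smooth connected quasi-projective variety. Fix a normal projective compactification whose boundary supports a Cartier divisor. A function on $Y$ has *degree at most $m$* if its poles along the boundary have order at most $m$. Another compactification changes the degree by a bounded factor.

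Cusp forms of fixed level with weight in $\mathcal W_m$ have degree $O(m)$, since they extend to a toroidal compactification. Applying a fixed vector field raises the degree by a bounded amount.

**Lemma 2.2.** *Let $W\subset Y^{\mathrm{an}}$ be a non-empty finite union of strictly affinoid domains, and let $G$ range over functions of degree at most $m$.*

1. *For any other such domain $W'$, there is $C$ with $|G|_{W'}\le C^m|G|_W$.*
2. *For any $\gamma>1$, there is a neighbourhood $W'$ of $W$ with $|G|_{W'}\le\gamma^m|G|_W$.*

*Proof.* By the Gerritzen–Grauert theorem and approximation, $W$ is a finite union of sets $\{|h_1|,\dots,|h_s|\le1\}\subset Y_0^{\mathrm{an}}$, where $Y_0=\operatorname{Spec}L[h_1,\dots,h_s]$ is open in $Y$. It suffices to prove, when $W$ is one such set, that
$$|G(y)|\le\max(1,|h_1(y)|,\dots,|h_s(y)|)^{Cm}\,|G|_W\qquad(y\in Y_0^{\mathrm{an}}).$$
This gives (2). It also gives (1), because the Shilov boundary of $W'$ is a finite subset of $Y_0^{\mathrm{an}}$.

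After adding generators, we may assume that $R=\mathcal O[h_1,\dots,h_s]$ is normal. It is then the unit ball of $|\cdot|_W$ in $R[1/p]$. Replacing $G$ by a scalar multiple of a power, we may assume $|G|_W=1$. Let $R_m$ be the $\mathcal O$-span of the monomials in the $h_i$ of degree at most $m$. The bound on poles gives $G\in R\cap R_{Cm}[1/p]$. So it remains to show that $R\cap R_m[1/p]\subseteq R_{Cm}$.

Let $v$ be the valuation of a height one prime of $R$ above $\varpi$. Consider the graded ring $\bigoplus_mR_m$ and its maximal ideal $\mathfrak n=(\varpi)+\bigoplus_{m>0}R_m$. The completion at $\mathfrak n$ is the domain $\prod_mR_m\subset R[[z]]$. The function $(G_m)\mapsto\min_m(v(G_m)+m)$ is a divisorial valuation centred at $\mathfrak n$.

An element of $R_m\setminus\varpi R_m$, placed in degree $m$, is not in $\mathfrak n^{m+1}$. By Theorem 2.1 it has $v\le Cm$. Hence
$$R\cap R_m[1/p]\subseteq\varpi^{-Cm}R_m .$$

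Finally, choose relations among the $h_i$ that lift a Gröbner basis of the ideal of relations modulo $\varpi$, for an order refining the degree. Let $c$ bound their degrees. Division by these relations gives $R\cap\varpi^{-1}R_m\subseteq R_{m+c}$. Applying this $Cm$ times proves the claim. ∎

## 3. Hecke operators on supersingular discs

### 3.1. Analyticity of the Hecke action

For modular curves, Pan [Pa2] used Scholze's fake Hasse invariants to show that the Hecke action on overconvergent forms is analytic, and deduced Gouvêa's conjecture by density. We obtain a Hilbert version by restricting to a supersingular Hecke orbit, a device due to Serre [Se] and developed by Howe [Ho2].

**Proposition 3.1.** *Fix $n$. After enlarging $L$, there is a Hecke-stable finite disjoint union of closed balls $\mathcal B\subset\mathcal F_n$ that meets every component of $\mathcal T$ and has the following properties. Let $\mathcal S$ be the closure of $\bigoplus_{\lambda\ \mathrm{regular}}S_\lambda(N')$ in $\mathcal O(\mathcal B)$.*

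1. *$\mathcal S$ contains the restriction of every analytic function on $\mathcal F_n$.*
2. *$\mathbb T'$ acts on $\mathcal S$, and elements of $\mathfrak m'^j$ have operator norm at most $C\tau^j$. Hence $\mathcal O(\mathcal Z')$ acts on $\mathcal S$.*
3. *If $f\in\mathcal O(\mathcal F_n)$ has weight $(\kappa,\nu)$, then $P_\sigma(a_\sigma)$ kills $f|_{\mathcal B}$.*

*Proof.* Choose an elliptic curve $E$ with supersingular reduction whose Hasse invariant has valuation less than $\epsilon_n/d$. Choose $y\in\mathcal F_n$ above $E\otimes\mathcal O_F$. Enlarge $L$ so that these data are rational and the Frobenius of the reduction of $E$ is an integer.

Galois then acts by scalars on prime-to-$p$ torsion, so the whole Hecke orbit of $y$ is $L$-rational. Translating the integral model by an element of $\mathbf M(L)$, we may assume that the orbit lies in $\mathcal T(\mathcal O)$. Its closure $\Omega$ is compact. It meets every component, since the primes $v\nmid N'p$ generate the narrow class group.

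Let $\mathcal B_s$ be the locus of points congruent modulo $p^s$ to a point of $\Omega$. By smoothness it is a finite disjoint union of balls. Over each ball the Hecke correspondences split completely, and each branch maps the ball isomorphically onto another one. Thus $\mathcal B_s$ is Hecke-stable. For large $s$ it lies in $\mathcal F_n$, because the ball around $y$ does.

(1) Choose cusp forms $H_i$ of large parallel weight with no common zero on $X$. Each $\mathcal T[1/H_i]$ is affine. Its finitely many homogeneous generators become cusp forms of regular weight after multiplication by a power of $H_i$. So finitely many such cusp forms define a locally closed immersion $\mathcal T\to\mathbb A^h\setminus\{0\}$.

Cover $\Omega$ by disjoint balls in $\mathbb A^h$ of equal radius. Take the radius so small that the balls avoid $0$, that $\mathcal T$ is closed in them, and that their intersection with $\mathcal T$ lies in $\mathcal F_n$. A function on $\mathcal F_n$ then lifts to these balls. Extend it by zero to the ball of the same radius around $0$.

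Polynomials are dense in the functions on a finite disjoint union of balls of equal radius, by the one-variable case. Our function is therefore a limit of polynomials without constant term, and these are sums of cusp forms of regular weight. Take $\mathcal B=\mathcal B_s$, with $s\geq1$ so large that it lies in the chosen balls.

(2) In the coordinates of the balls, any composite of branches of Hecke correspondences has the form
$$t\longmapsto c_0+c_1(t)+p^sc_2(t)+p^{2s}c_3(t)+\cdots,$$
where $c_i$ is homogeneous of degree $i$ over $\mathcal O$. Modulo any power of $p$ there are only finitely many such maps. Hence the closure of $\mathcal H'$ in $\operatorname{End}(\mathcal S)$ is compact for the operator norm.

Restriction to classical forms is a continuous bijection from this closure to $\mathbb T'$, and so is a homeomorphism. Thus some power of $\mathfrak m'$ has norm at most $|p|$, which gives (2).

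(3) Let $\mathbf a_\sigma\in\operatorname{Lie}\mathbf M$ be the element acting by $a_\sigma$ in weight $(k,a)$. As a vector field, it acts boundedly on $\mathcal O(\mathcal B)$, and it preserves $\mathcal S$. The operator $P_\sigma(\mathbf a_\sigma)$ kills classical eigenforms, hence all of $\mathcal S$. Now apply it to $f|_{\mathcal B}$. ∎

### 3.2. Bounds that are uniform in the weight

We give $\mathbb T_\lambda[1/p]$ the norm with unit ball $\mathbb T_\lambda$. The following bound is for this norm, and so controls congruences between eigenforms.

**Corollary 3.2.** *There are $r_1<1$ and $C$ such that, for all $\lambda\in\mathcal W_m$, the map $\mathbb T\to\mathbb T_\lambda$ extends to a map $A_{r_1}\to\mathbb T_\lambda[1/p]$ of norm at most $C^m$.*

*Proof.* Let $\mu\colon\mathbb T_\lambda\to\mathcal O$ be linear. It is a linear combination of classical points $x$ of weight $\lambda$. Let $g$ be the same combination of the $g_x$. Its non-zero coefficients are of the form $\xi^{-a}\mu(T_{\xi\mathfrak a})$, so $|g|_{\mathcal F_n^{\mathrm{ord}}}=|g|_{\mathcal I}\le1$.

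Let $T\in\mathcal H'$ have image in $\mathfrak m'^j$. We use Proposition 3.1, and apply Lemma 2.2(1) twice on the components of the torsor at level $K_0(p^2)$. This gives
$$|\mu(T)|\le|Tg|_{\mathcal F_n^{\mathrm{ord}}}\le C^m|Tg|_{\mathcal B}\le C^{m+1}\tau^j|g|_{\mathcal B}\le C^{2m+1}\tau^j .$$
Such $T$ have dense image in $\mathfrak m^j$, and $\mu$ was arbitrary. The claim follows from §2.3. ∎

## 4. Classical points of $\mathcal Z$

### 4.1. Counting classical points on a component

For a minimal prime $\mathfrak p$ of $\mathbb T$, let $\mathcal Z_m(\mathfrak p)$ be the set of points of $\mathcal Z_m$ at which $\mathfrak p$ vanishes. The next proof uses Dickson invariants in place of Hasse invariants, an idea familiar from the work of Ash–Stevens and Edixhoven–Khare.

**Proposition 4.1.** *For large $m$ we have $\#\mathcal Z_m(\mathfrak p)\ge cm^{2d+1}$.*

*Proof.* Let $B/F$ be a quaternion algebra split at all finite places and at exactly $i\in\{0,1\}$ real places, where $i\equiv d\bmod2$. Write $H^*(W)$ for the cohomology of its arithmetic orbifold of level $K_1(N)$, formed modulo the centre. Here $W$ is an $\mathcal O[\mathrm{GL}_2(\mathcal O_p)]$-module on which the global units in $K_1(N)$ act trivially.

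Put $V_\lambda=\bigotimes_\sigma\operatorname{Sym}^{k_\sigma-2}\mathcal O^2\otimes\det^{a_\sigma}$, with the action normalised to match §2.1. By Jacquet–Langlands and Eichler–Shimura, $H^i(V_\lambda)[1/p]$ consists of the classical points of weight $\lambda$, each with positive bounded multiplicity, and a non-cuspidal part of bounded dimension.

Choose a normal open subgroup of $K_1(N)$, smaller only at $p$, for which the orbifold is a manifold. Let $h$ be its index. Fix $v\nmid Np$ and put
$$T_1=h\big(T_v^2-(1+\mathrm N v)^2S_v\big).$$
Then $T_1$ kills $H^{i\pm1}(W)$ for all $W$ finitely generated over $\mathcal O$. To see this, use restriction and corestriction to pass to the manifold, where there is nothing to prove for $i=0$. For $i=1$, the relation holds on $H^0$ by strong approximation, and on $H^2$ by Poincaré duality. On the other hand, $T_1$ vanishes at no classical point, since local components of cusp forms are generic.

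Choose a non-zero $T_0\in\mathbb T$ lying in all minimal primes other than $\mathfrak p$. Lift it to the profinite completion of $\mathcal H$, which acts on all these cohomology groups. It is non-zero at some classical point, of weight $\lambda_0=(k_0,a_0)$ say. Fix $s$ with $p^s>\max_\sigma k_{0,\sigma}$ and
$$T_1^3T_0H^i(V_{\lambda_0}/\varpi^s)\ne0.\tag{4.1}$$

Choose two algebraically independent $\mathrm{GL}_2(\mathbb F)$-invariant forms in $\mathbb F[x,y]$ of equal degree, divisible by $2\#\mathbb F^\times$. Lift them to $\mathcal O$ and raise them to the power $p^s$. The resulting forms $I_1,I_2$ are invariant modulo $\varpi^s$. Call their degree $2D$. Consider the weights
$$k_\sigma=k_{0,\sigma}+2Dn_\sigma,\qquad a_\sigma=a_{0,\sigma}+D(u-n_\sigma),\qquad u,n_\sigma\in\mathbb Z_{\ge0}.$$

Multiplying each $\sigma$-factor by the monomials of degree $n_\sigma$ in $I_1,I_2$ gives an equivariant map
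$$(V_{\lambda_0}/\varpi^s)^{b}\longrightarrow V_\lambda/\varpi^s,\qquad b=\prod_\sigma(n_\sigma+1).$$
It is injective modulo $\varpi$, because monomials of degree less than $p^s$ are linearly independent over $\mathbb F[x^{p^s},y^{p^s}]$. Hence it is injective, and the kernel of the induced map on $H^i$ is killed by $T_1$.

Let $b'$ be the rank of $T_0H^i(V_\lambda)$. The operator $T_1$ kills the torsion of $H^i(V_\lambda)$ and the cokernel of $H^i(V_\lambda)\to H^i(V_\lambda/\varpi^s)$. So $T_1^2T_0H^i(V_\lambda/\varpi^s)$ is generated by $b'$ elements over $\mathcal O$. It has the $b$-th power of the module (4.1) as a subquotient. Therefore $b'\ge b$.

It follows that $T_0$ is non-zero at no fewer than $cb-C$ classical points of weight $\lambda$. At all of these, $\mathfrak p$ vanishes. Summing over $(u,n)$ with $\lambda\in\mathcal W_m$ proves the proposition. ∎

### 4.2. The dimension of $\mathcal Z$

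We use the standard tangent space argument; compare [Al] and, for $F=\mathbb Q$ and $p=2$, the dimension theorem of [OA2].

**Proposition 4.2.** *We have $\dim\mathbb T\le2d+2$.*

*Proof.* The number of CM points of level $N$ and given weight is bounded, and $\#\mathcal W_m=O(m^{d+1})$. By Proposition 4.1, each component therefore contains a classical point $x$ without CM. For such a form, Newton and Thorne [NT, Thm. B] prove that $H^1_f(F,\operatorname{ad}^0\rho_x)=0$, with no further hypothesis.

Let $S$ be the set of places dividing $Np\infty$. As $\rho_x$ is irreducible, the tangent space of $\mathcal Z$ at $x$ embeds in $H^1(G_{F,S},\operatorname{ad}\rho_x)$. On the kernel of $d\mathbf w$, the deformation of the determinant is an additive character unramified at $p$, and so vanishes.

This kernel thus embeds in $H^1(G_{F,S},\operatorname{ad}^0\rho_x)$, and hence in the sum of the local quotients $H^1/H^1_f$ at $v\mid Np$. By local duality that sum has dimension
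$$\sum_{v\mid Np}\dim H^1_f(F_v,\operatorname{ad}^0\rho_x(1))=2d+\sum_{v\mid Np}\dim H^0(F_v,\operatorname{ad}^0\rho_x(1))=2d.$$
The groups $H^0$ vanish by local-global compatibility and genericity. So the tangent space has dimension at most $2d+1$. ∎

From now on we choose $\Lambda\to\mathbb T$ with $e=2d+1$ variables.

### 4.3. Proof of the Schwarz lemma

Fix $r_1<r_2<r_3<1$, with $r_1$ as in Corollary 3.2.

**Lemma 4.3.** *There is $\tau<1$ such that, for large $m$, every $Q\in\Lambda_{r_3}$ vanishing on $\mathcal Z_m(\mathfrak p)$ satisfies $|Q|_{r_2}\le\tau^m|Q|_{r_3}$. In particular, $\Lambda\to\mathbb T/\mathfrak p$ is injective.*

*Proof.* Let $E_\lambda$ be the torsion-free quotient of $\mathbb T_\lambda/\mathfrak p\mathbb T_\lambda$, and put $E=\prod_{\lambda\in\mathcal W_m}E_\lambda$. By Proposition 4.1, $E$ has rank at least $cm^e$. By Corollary 3.2, the evaluation map $\operatorname{ev}\colon A_{r_1}\to E[1/p]$ has norm at most $C^m$.

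At a point of weight $\lambda$, the functions $\mathbf w$ and $\operatorname{disc}P_\sigma$ take the values $w$ and $(k_\sigma-1)^2$, which determine $\lambda$. The Lagrange polynomials for the nodes $0,1,\dots,m$ and for $0^2,1^2,\dots,m^2$ have denominators dividing $(2m)!$. So the idempotent of each $E_\lambda$ lifts to an element of $A_{r_2}$ of norm at most $C^m$. Since $\mathbb T$ surjects onto each $E_\lambda$, every element of $E$ has the form
$$\operatorname{ev}\Big(\sum_ih_ib_i\Big),\qquad h_i\in\Lambda_{r_2},\quad|h_i|_{r_2}\le C^m .$$

Assume $Q\neq0$. Among the terms of $Q$ that attain $|Q|_{r_2}$, let $t^\alpha$ be the largest monomial for a graded monomial order. Divide each $h_i$ by $Q$ in the Tate algebra. The remainder has no larger norm, and contains no monomial divisible by $t^\alpha$. As $\operatorname{ev}(Q)=0$, we may replace $h_i$ by this remainder.

Choose an integer $K$ with $C^2(r_1/r_2)^K<1$. The terms of degree greater than $Km$ then evaluate into $\varpi E$. By Nakayama's lemma, $E[1/p]$ is spanned by the $\operatorname{ev}(t^\beta b_i)$ with $|\beta|\le Km$ and $t^\alpha\nmid t^\beta$. Counting these gives
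$$cm^e\le l\,|\alpha|\,(Km+1)^{e-1}.$$
Hence $|\alpha|\ge c'm$ for some $c'>0$. The term in $t^\alpha$ now shows that $|Q|_{r_2}\le(r_2/r_3)^{c'm}|Q|_{r_3}$. ∎

*Proof of Theorem 1.4.* Let $r'>\max(r,r_3)$, to be chosen below. All classical points lie in $\operatorname{Sp}A_{r'}$ by Corollary 3.2. Let $T=\sum h_ib_i$ vanish on $\mathcal Z_m$, with $|h_i|_{r'}\le1$. We may assume that $m$ is large.

Truncating the $h_i$ in degree $m$ gives $T=T'+T''$, with
$$\|T''\|_r\le(r/r')^m .$$
Choose $\alpha\in\mathcal O$ with $|\varpi|r'^m<|\alpha|\le r'^m$. Then $U=\alpha T'$ lies in $\mathbb T$.

Fix a minimal prime $\mathfrak p$, and let $\operatorname{Nm}$ be the norm of the finite extension of domains $\Lambda\subset\mathbb T/\mathfrak p$. As $\Lambda$ is normal, the characteristic polynomial of $\sum h_ib_i$ has coefficients that are polynomials in the $h_i$ over $\Lambda$. By Cayley–Hamilton, $\operatorname{Nm}(T)$ vanishes on $\mathcal Z_m(\mathfrak p)$.

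Lemma 4.3 gives $|\operatorname{Nm}(T)|_{r_2}\le\tau^m$. Truncation changes $\operatorname{Nm}(T)$ by at most $(r_2/r_3)^m$ in this norm. Therefore
$$|\operatorname{Nm}(U)|_{r_2}\le\tau_1^m,$$
with $\tau_1<1$ independent of $r'$.

The norm $|\cdot|_{r_2}$ has finitely many extensions to the fraction field of $\mathbb T/\mathfrak p$. Each is a divisorial valuation centred at the maximal ideal of this complete local domain. For at least one of them, $U$ has valuation at least $cm$.

Theorem 2.1 now shows that $U\in\mathfrak m^{\lfloor cm\rfloor}+\mathfrak p$, after decreasing $c$. The Artin–Rees lemma for $\mathbb T\subset\prod_{\mathfrak p}\mathbb T/\mathfrak p$ gives $U\in\mathfrak m^{\lfloor cm\rfloor-C}$. Hence $\|U\|_r\le C\tau_2^m$, where $\tau_2<1$ depends on $r$ but not on $r'$. Altogether,
$$\|T\|_r\le C\max(\tau_2/r',\,r/r')^m .$$
It remains to choose $r'>\tau_2$. ∎

## 5. $q$-expansion principles

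### 5.1. Detecting overconvergence

We work on neighbourhoods of the Igusa tower in $\mathcal P$, as in the theory of nearly overconvergent forms of [AI] and [GPR].

**Proposition 5.1.** *Every distribution $\mu$ on $\mathcal Z_{\kappa,\nu}$ is $\mu_f$ for some $f\in S^\dagger_{\kappa,\nu}$.*

*Proof.* **Step 1: approximation.** Choose $r$ with $\mu\in A_r'$, and let $r'$ be as in Theorem 1.4. On the ideal of $\mathcal Z_m$ in $A_{r'}$, the form $\mu$ has norm at most $C\tau^m$. Extend this restriction by Hahn–Banach and subtract it from $\mu$. We obtain $\mu_m\in A'_{r'}$, a linear combination of evaluations at points of $\mathcal Z_m$, with
$$\|\mu-\mu_m\|\le C\tau^m .$$

Embed $\mathcal O_p^\times$ in $\mathbb G_m^\Sigma$, with coordinates $\xi_\sigma$. Let $\mathcal D$ be the union of the closed polydiscs of a small radius around its points. The extension of $\nu$ by zero to $\mathcal O_p$ is locally analytic. By Amice's theorem, if the radius is small enough, its truncated Mahler expansions $\nu_m\in L[\xi_\sigma]$, of degree at most $m$, satisfy $|\nu-\nu_m|_{\mathcal D}\le C\tau^m$.

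Put $\mathcal E=\mathcal O(\mathcal D)\widehat\otimes A'_{r'}$. Then $\phi_m=\nu_m\otimes\mu_m$ and $\phi=\nu\otimes\mu$ satisfy
$$\|\phi-\phi_m\|\le C\tau^m.\tag{5.1}$$

**Step 2: a Kirillov model.** Let $\mathcal E_0\subset\mathcal E$ be the $L$-rational part of the span of the linearly independent elements $\xi^\alpha\otimes x$. Here $x\in\bigcup_m\mathcal Z_m$ has weight $(k(x),a(x))$, and $\alpha\in\mathbb Z^\Sigma$ satisfies $\alpha+a(x)\ge0$. All $\phi_m$ lie in $\mathcal E_0$. Define a linear map by
$$\Phi(\xi^\alpha\otimes x)=\theta^{\alpha+a(x)}g_x .$$
This is a function on $\mathcal P$ at level $K_0(p^2)$, of weight $(\mathbf w(x)+2\alpha,-\alpha)$. We use the canonical subgroup to identify that level with tame level near $\mathcal I$.

Its $q$-expansion coefficients are $(u\xi)^\alpha T_{\xi\mathfrak a}(x)$ for $\xi\mathfrak a$ prime to $Np$, and zero otherwise. Each coefficient is thus a linear form on $\mathcal E$ of norm at most $1$, so
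$$|\Phi(\psi)|_{\mathcal I}\le\|\psi\|\qquad(\psi\in\mathcal E_0).\tag{5.2}$$

Write $\partial_\sigma=\xi_\sigma\,\partial/\partial\xi_\sigma$. Under $\Phi$, the action of $\operatorname{Lie}\mathbf M$ comes from linear combinations of the $\partial_\sigma$ and $\mathbf w$. By (2.1),
$$\delta_\sigma\Phi(\psi)=\Phi\big(\xi_\sigma^{-1}P_\sigma(-\partial_\sigma)\psi\big).\tag{5.3}$$
All these operators preserve $\mathcal E_0$ and are bounded on $\mathcal E$. Also, $(t,u)\in\mathbf M_\infty$ acts through the isometry that substitutes $ut^{-2}\xi$ for $\xi$ and multiplies by $\eta(t)^{-1}$.

Choose $n$, and a closed ball $\mathbf U\subset\mathbb G_a^\Sigma$ around $0$, so that all elements of $\mathbf U$ and of the identity component of $\mathbf M_n$ are exponentials of Lie algebra elements of norm at most $|p|^2$ on $\mathcal E$. Let $W\subset\mathcal P^{\mathrm{an}}$ be the $\mathbf U$-orbit of the unit root section over $\mathcal F_n^{\mathrm{ord}}$. It is a quasi-compact polydisc bundle over $\mathcal F_n^{\mathrm{ord}}$, whose $\mathbb C_p$-points are the $\mathbf M_n\mathbf U$-translates of $\mathcal I$. Taylor's formula and (5.2) give
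$$|\Phi(\psi)|_W\le\|\psi\|\qquad(\psi\in\mathcal E_0).\tag{5.4}$$

**Step 3: convergence beyond the ordinary locus.** The function $\Phi(\phi_{m+1}-\phi_m)$ has degree $O(m)$. By (5.1) and (5.4), it is bounded by $C\tau^m$ on $W$. By Lemma 2.2(2), it is bounded by $C\tau^{m/2}$ on a neighbourhood of $W$ independent of $m$. So $\Phi(\phi_m)$ converges there to an analytic function $G$.

Since $\mu$ is a distribution on $\mathcal Z_{\kappa,\nu}$, we have
$$P_\sigma(-\partial_\sigma)\phi=\nu\otimes P_\sigma(a_\sigma)\mu=0,$$
and $\mathbf M_\infty$ acts on $\phi$ by $\kappa(t)^{-1}\nu(u)$. By (5.3) and (5.4), all $\delta_\sigma G$ vanish on $W$. Hence $G|_W$ descends to a function $f$ on $\mathcal F_n^{\mathrm{ord}}$.

The function $f$ has weight $(\kappa,\nu)$ under $\mathbf M_\infty$, and so under $\mathbf M_n$ by Zariski density. On $\mathcal I$ it is a uniform limit of $p$-adic cusp forms. It is therefore a depleted $p$-adic cusp form of level $N^3$, on which the Hecke operators act through $\mathbb T$, and $\mu_f=\mu$.

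**Step 4: descent.** Cover $\mathcal X_{\mathrm{gd}}(0)$ by the generic fibres of finitely many affine opens of the integral model. On each, approximate the unit root splitting within $\mathbf U$ by an algebraic splitting. Pulling $G$ back along it extends $f$ to a neighbourhood of the corresponding piece of $\mathcal F_n^{\mathrm{ord}}$.

By the identity theorem these germs agree on overlaps and remain homogeneous. They therefore glue. By compactness, $f$ extends over $\mathcal X_{\mathrm{gd}}(\epsilon)$ for some $\epsilon>0$. As a $p$-adic cusp form, it is already defined on the ordinary locus of the toroidal compactification. These two opens cover the $\epsilon$-locus, so $f\in S^\dagger_{\kappa,\nu}$. ∎

### 5.2. Detecting the Sen weights

**Proposition 5.2.** *Let $f$ be any overconvergent cusp form of level $N'$ and weight $(\kappa,\nu)$. For any $\mathfrak a$ and $\xi$, the linear form $\mu(T)=c_{\mathfrak a}(\xi,Tf)$ on $\mathcal H'$ extends to a distribution on $\mathcal Z'_{\kappa,\nu}$.*

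*Proof.* Let $f$ be defined on $\mathcal F_n$. We first find $\mathcal B$ as in Proposition 3.1, and $\gamma>0$, with
$$|\mu(T)|\le C\,|Tf|_{\mathcal B}^{\gamma}\qquad(T\in\mathcal H').\tag{5.5}$$

Work on the component of $\mathcal X^*$ indexed by $\mathfrak a$. Its ordinary locus $\mathcal X^*(0)$ has irreducible reduction; let $\zeta$ be its Gauss point. Let $\operatorname{Sp}R$ be the connected component of the affinoid $\mathcal X^*(\epsilon_n)$ containing it.

As $\mathcal X^*$ is proper, the connected set $\mathcal X^*(0)$ lies in the interior of $\operatorname{Sp}R$. It thus lies in the open formal fibre of a single maximal ideal $\mathfrak n\subset R^\circ$. By compactness, so does $\mathcal X^*(\epsilon_{n'})$ for some $n'\ge n$. Choose $\mathcal B\subset\mathcal F_{n'}$.

The ring $R^\circ_{\mathfrak n}$ is excellent and normal, so its completion is a domain. Some ball of $\mathcal B$ maps onto a ball in the formal fibre, whose Gauss norm is a divisorial valuation centred at $\mathfrak n$. The point $\zeta$ is centred at $\mathfrak n$ as well. Theorem 2.1 therefore gives
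$$|g(\zeta)|\le C|g|_{\mathcal B}^\gamma\qquad(g\in R^\circ).$$

Choose a non-zero form $h$ of weight $(\kappa^{-1},\nu^{-1})$ over $\operatorname{Sp}R$. One exists because the direct image of the line bundle from the toroidal compactification is coherent of generic rank one. The Hecke operators do not increase the supremum norm on $\mathcal F_n$. After scaling $h$, we thus have $h\cdot Tf\in R^\circ$ for all $T\in\mathcal H'$. Since $|h(\zeta)|\ne0$ and $|\mu(T)|\le|(Tf)(\zeta)|$, we obtain (5.5).

By Proposition 3.1(2), $\mu$ now extends to $\mathbb T'$, where (5.5) still holds, and it is bounded by $C\tau^j$ on $\mathfrak m'^j$. So $\mu$ is a distribution on $\mathcal Z'$. By §2.3 it is killed by $\eta(t)-\kappa\nu^{-2}(t)$.

It remains to show that $\mu(Q)=0$ for $Q\in P_\sigma(a_\sigma)\mathcal O(\mathcal Z')$. Let $Q_m\in\mathbb T'[1/p]$ be the truncation of $Q$ in degree $m$, in coordinates as in §2.3. By Proposition 3.1(3), $Q$ kills $f|_{\mathcal B}$. Hence $|Q_mf|_{\mathcal B}\le C\tau^m$.

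For every $r<1$, the denominators of $Q_m$ are $O(r^{-m})$. Applying (5.5) to an integral multiple of $Q_m$ gives
$$|\mu(Q_m)|=O(r^{-m}\tau^{\gamma m}).$$
Taking $r>\tau^\gamma$ shows that $\mu(Q)=\lim\mu(Q_m)=0$. ∎

*Proof of Theorem 1.3.* Let $f\in S^\dagger_{\kappa,\nu}$. By Proposition 5.2, $\mu_f$ is a distribution on $\mathcal Z'_{\kappa,\nu}$. It factors through $\mathbb T$, so it is a distribution on $\mathcal Z_{\kappa,\nu}$. The map $f\mapsto\mu_f$ is injective by (1.1) and surjective by Proposition 5.1.

Both sides are countable inductive limits of Banach spaces, on which the $q$-expansion coefficients are continuous and separate points. The closed graph theorem shows that the map is a homeomorphism. The criterion (1)–(2) follows from §2.3 and (1.1).

Finally, by Krull's intersection theorem, a function on $\mathcal Z_{\kappa,\nu}$ killed by all distributions that factor through Artinian quotients is zero. As $\mathcal O(\mathcal Z_{\kappa,\nu})$ is reflexive, these distributions are dense. They correspond to sums of generalised eigenforms over $\overline L$. ∎

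*Proof of Theorem 1.1.* Given that $\eta_x=\kappa\nu^{-2}$, condition (3) says that $x\in\mathcal Z_{\kappa,\nu}$. Proposition 5.1, applied to evaluation at $x$, then gives (2), and (2) implies (1).

Assume (1), and choose $N'$ divisible by the level of the eigenform. Apply Proposition 5.2 to one of its non-zero coefficients. Evaluation at $x$ is then a distribution on $\mathcal Z'_{\kappa,\nu}$, which gives (3).

For the last assertion, choose a Sen weight $a_\sigma$ of $\rho_x$ for each $\sigma$. After enlarging $L$, extend $t\mapsto t^{-a}$ to a character $\nu$ of $\mathcal O_p^\times$, and put $\kappa=\nu^2\eta_x$. ∎
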